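# Nucleation and growth without monotonicity: the lifetime of metastable states in Pirogov–Sinai models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a lattice spin system on $\mathbb Z^d$, $d\ge2$, with finite range interactions and two ground states, at a fixed low temperature and at a small distance $h$ from its first order transition. It evolves under an arbitrary reversible Glauber dynamics. We assume no symmetry, no correlation inequality and no attractivity. We prove that, as $h\to0$, the lifetime of the metastable state of the infinite system behaves like
$$\exp\Big(\frac{\Gamma}{d+1}\,(\beta\Delta h)^{1-d}\Big),$$
where $\Delta$ is the jump of the order parameter and $\Gamma$ is the free energy of the critical Wulff droplet. The Wulff construction for this class of models is established along the way.

## 1. Introduction

We study how long a metastable phase survives in infinite volume near a general first order phase transition. Section 1.1 reviews earlier work, and Section 1.2 describes the difficulties caused by the lack of monotonicity. The results are in Section 1.3, and the proof is outlined in Section 1.4.

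### 1.1. Background

In the classical picture, critical droplets of the stable phase appear at a small rate $I$ per unit volume and then spread at a speed $v$. The origin is reached at a time $t$ such that $I\,t\,(vt)^d\approx1$. When $\ln v$ is negligible compared with $\ln I$, the lifetime is of order $I^{-1/(d+1)}$.

This picture has been justified for the Ising model in two regimes. For a fixed field and vanishing temperature, the exact exponent was found by Dehghanpour and Schonmann [10] for $d=2$, and by Cerf and Manzo [8] in every dimension. For a fixed temperature and a vanishing field $h$, Schonmann [20] proved that the logarithm of the lifetime is of order $h^{1-d}$. Schonmann and Shlosman [21] obtained the sharp constant for $d=2$ in terms of the Wulff droplet. Bodineau, Graham and Wouts [4] extended their upper bound to $d\ge3$.

All the sharp results in infinite volume that we know of rest on attractivity. One freezes the spins outside a well chosen region to $-1$ and follows a single droplet inside it. By monotonicity, the true process can only do better. Gaudillière, Milanesi and Vares [13] allow general rates, but they treat the planar Ising model in a box of side of order $1/h$, where growth over long distances plays no role.

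The heuristics have nothing to do with monotonicity, and a generic Hamiltonian satisfies no correlation inequality. The general framework for first order transitions at low temperature is the Pirogov–Sinai theory [6, 24]. The general definition of a metastable state, due to Penrose and Lebowitz [19], is a Gibbs measure from which the fluctuations leading to the stable phase have been removed; see also [7]. These two works bound the escape rate per unit volume, which does not tell when the metastable phase actually disappears. Here we determine this time for two-phase Pirogov–Sinai models, in every dimension and for every reversible Glauber dynamics.

### 1.2. Three obstacles

*Traps.* Without monotonicity we cannot prescribe the way a droplet grows. We only know that free energy is dissipated. A supercritical droplet might therefore turn into a large porous structure and get stuck. Since nothing is known about the regularity of the surface tension, we cannot exclude that locally stable structures of this kind exist. We prove instead that their free energy is higher than that of the metastable phase (Lemma 4.2).

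*Persistence.* Our lower bound on the speed of growth is far smaller than the speed at which information travels. A droplet thus feels many other droplets long before it meets them, and their influence has no sign. We control it through the flux of free energy across the boundary of a large box, refining an estimate of Holley and Stroock [15].

*Surface tension.* The $L^1$ theory of the Wulff crystal [3, 9] uses correlation inequalities. Bodineau and Presutti [5] treated a particular model without spin flip symmetry, and Shlosman [23] noted that the planar theory extends to the Pirogov–Sinai class. We need the general case in all dimensions, and we prove it in Section 3.

### 1.3. Main results

Let $S$ be a finite set containing two symbols $+$ and $-$. We write $\theta_x$ for the shifts of $S^{\mathbb Z^d}$ and $B_r(x)$ for the balls of the supremum norm. We fix $r\ge1$ and two functions $U,M$ of the spins in $B_r(0)$. The formal Hamiltonian is
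$$\beta\sum_x(U-\lambda M)(\theta_x\sigma).$$

*Hypothesis on the Hamiltonian.* We have $U\ge0$, and $U(\sigma)=0$ if and only if $\sigma$ is identically $+$ or identically $-$ on $B_r(0)$. Moreover $M(\boldsymbol+)>M(\boldsymbol-)$.

For instance, one may add to the Ising Hamiltonian any nonnegative many-body interaction of finite range which vanishes on the two constant configurations, however strong.

For $\beta$ large, the Pirogov–Sinai theory provides a value $\lambda_\beta$ at which two phases $\mu^+,\mu^-$ coexist, with $\Delta=\mu^+(M)-\mu^-(M)>0$. We take $\lambda=\lambda_\beta+h$ with $h>0$, and we set
$$N=\frac1{\beta\Delta h},\qquad s=N^{d-1},\qquad m=\frac{M-\mu^-(M)}{\Delta},\qquad H_x=\beta(U-\lambda_\beta M)\circ\theta_x .$$
Up to a constant, the Hamiltonian is $\sum_xH_x-N^{-1}\sum_xm\circ\theta_x$.

*Hypothesis on the dynamics.* The spin at $x$ jumps to the value $a\ne\sigma(x)$ at rate $c(\theta_x\sigma,a)$. The rates satisfy detailed balance. They have finite range and are bounded away from $0$ and $\infty$, uniformly in $h$.

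In Section 3 we construct a continuous positive surface tension $\tau$. The Wulff crystal is the set of the points $y$ such that $y\cdot\mathbf n\le\tau(\mathbf n)$ for every unit vector $\mathbf n$. Let $w$ be the surface energy of its dilate of unit volume. The free energy of a Wulff droplet of volume $V$ is $\mathcal F(V)=wV^{(d-1)/d}-V$. Its maximum $\Gamma$ is reached at $V_c$, and we put $\kappa_d=\Gamma/(d+1)$:
$$V_c=\Big(\frac{(d-1)w}{d}\Big)^d,\qquad\Gamma=\frac{V_c}{d-1},\qquad\kappa_d=\frac{\Gamma}{d+1}.$$

We now define the metastable state. The *profile* of $\sigma$ is the function $u_\sigma(y)=m(\theta_{\lfloor Ny\rfloor}\sigma)$ on $\mathbb R^d$. Its local averages are close to $0$ in the minus phase and to $1$ in the plus phase. Let $Q_R$ be the cube of side $R$ centered at $0$. Let $\pi$ be the Gibbs measure on a discrete torus $\mathbb T$. In the spirit of [19], we penalize the cells which contain a supercritical amount of plus phase:
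$$\nu_0(\sigma)\ \propto\ \pi(\sigma)\exp\Big(-\frac1{NR^d}\sum_{x\in\mathbb T}\phi(u_{\theta_x\sigma})\Big),\qquad\phi(u)=2\Big(\int_{Q_R}u-V_c\Big)^+ .$$
Thus the field is reversed for the mass in excess of $V_c$. A metastable state on $\mathbb Z^d$ is any weak limit point of these measures as $\mathbb T$ grows. We denote by $\nu_t$ the law at time $t$ of the original, unpenalized dynamics started from $\nu_0$.

**Theorem 1.1.** *Let $\beta$ be large enough. Let $\kappa>0$ be different from $\kappa_d$, and let $R$ be large enough, depending on $\kappa$. Start the dynamics on $\mathbb Z^d$ from a metastable state, and set $t_h=\exp(\kappa N^{d-1})$. For every local function $f$,*
$$\lim_{h\to0}\nu_{t_h}(f)=\begin{cases}\mu^-(f)&\text{if }\kappa<\kappa_d,\\ \mu^+(f)&\text{if }\kappa>\kappa_d.\end{cases}$$

For the planar Ising model, $\kappa_dN$ is the exponent of [21]. For fixed $h$ and $t$, the dynamics on large tori converge to the dynamics on $\mathbb Z^d$. Theorem 1.1 therefore follows from its finite volume version.

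**Theorem 1.2.** *Under the same hypotheses, the following limits hold as $h\to0$, uniformly over the tori of side at least $e^{\Gamma s}$.*

- *If $\kappa<\kappa_d$, then $\nu_t(f)\to\mu^-(f)$ uniformly over $t\le e^{\kappa s}$.*
- *If $\kappa>\kappa_d$, then $\nu_t(f)\to\mu^+(f)$ uniformly over $t\ge e^{\kappa s}$.*

These results concern the metastable state itself. Unlike [8, 21], they do not cover a start from the constant configuration $\boldsymbol-$. For a general dynamics this would require a separate control of the initial transient.

### 1.4. Strategy of the proof

Sections 2 and 3 show that a macroscopic set $E$ of plus phase has a weight $\exp(-sF(E))$, where $F$ is a surface energy minus a volume. The functional $F$ is submodular, whatever the microscopic interaction. This fact replaces the attractive inequality of [8, Lemma 3.2].

In Section 4 we use it to build paths of sets along which $F$ decreases. Section 5 turns these paths into lower bounds on the Dirichlet form. Section 6 shows that critical cells have probability about $e^{-\Gamma s}$ at most, which yields the first part of Theorem 1.2.

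The second part is proved in Section 7, and no individual droplet is followed. In a box of side about $e^{\kappa_ds}$, we show that the density of the law of the process becomes very small by a time about $e^{\kappa_ds}$. The rest of the system cannot supply enough free energy to undo this, so the box contains some plus phase for a very long time. As long as it also contains minus phase, free energy is dissipated along the interface. The total free energy available is bounded, hence the box must fill.

Throughout, $c,C$ denote positive constants independent of $N$, and $N$ is large. A quantity is SES if it is eventually smaller than $e^{-Ks}$ for every $K$. For a cube $Q$, we write $NQ$ for the set of the lattice points of its dilate. The Gibbs measure in $\Lambda$ with boundary condition $\xi$ is $\pi^\xi_\Lambda$. An index $0$, as in $\pi_0$ or $\pi^\xi_{\Lambda,0}$, means that $\lambda=\lambda_\beta$. We refer to [1, 16] for sets of finite perimeter.

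## 2. Contours and profiles

We first recall what we need from the Pirogov–Sinai theory. We then relate the profile to the large contours, and we describe how to exchange pieces of two configurations.

### 2.1. The Pirogov–Sinai theory

Distances and connectivity in $\mathbb Z^d$ refer to the supremum norm. For a configuration $\omega$, let $V^\pm(\omega)$ be the set of the sites $x$ such that $\omega\equiv\pm$ on $B_r(x)$. Let $D(\omega)$ be the set of the other sites. The sets $V^+$ and $V^-$ are never adjacent. A *contour* $\gamma$ is a finite component of $D(\omega)$ together with its spins. Its cardinality is $|\gamma|$, and $\widehat\gamma$ is its union with the finite components of its complement.

Let $\Lambda$ be finite and $a=\pm$. Consider the configurations equal to $a$ outside $\Lambda$ whose contours satisfy $d(\widehat\gamma,\Lambda^c)>1$, with the weights $\exp(-\sum_{x\in\Lambda}H_x)$. They define a partition function $Z^a_\Lambda$ and a probability $\mu^a_\Lambda$.

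For $\beta$ large, $\lambda_\beta$ is exponentially small in $\beta$ and the following facts hold, with a constant $b$ which tends to infinity with $\beta$. See [24, 6] and [12, Chapter 7].

**(P1)** We have $\ln Z^a_\Lambda=\sum_{X\subset\Lambda}\varphi^a(X)$, where $\varphi^a$ is translation invariant and carried by the finite connected sets. Moreover $\sum_{X\ni0}|\varphi^a(X)|e^{\operatorname{diam}X}\le1$, and the pressure $\mathfrak p=\sum_{X\ni0}\varphi^a(X)/|X|$ does not depend on $a$.

**(P2)** Under $\mu^a_\Lambda$, the probability that $\gamma_1,\dots,\gamma_n$ are external contours is at most $\prod_ie^{-b|\gamma_i|}$.

**(P3)** The measures $\mu^a_\Lambda$ converge to an ergodic measure $\mu^a$ as $d(0,\Lambda^c)\to\infty$. Every translation invariant Gibbs measure at $\lambda_\beta$ is a convex combination of $\mu^+$ and $\mu^-$.

We take $\beta$ so large that, summing over the finite connected sets decorated with spins,
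$$\sum_{\gamma\ni0}e^{-(b-2)|\gamma|}\le1.\tag{2.1}$$

### 2.2. The skeleton

Let $\Lambda=NQ$, and let $\omega$ be in the support of $\mu^-_\Lambda$. Let $[\omega]$ be the event that the contours of $\omega$ are contours of $\sigma$, and that no other contour of $\sigma$ surrounds one of them. Given $[\omega]$, the other contours are distributed according to $\mu^+_{V^+}\otimes\mu^-_{V^-\cap\Lambda}$, and
$$\mu^-_\Lambda([\omega])=e^{-\sum_{x\in D}H_x(\omega)}\,Z^+_{V^+}Z^-_{V^-\cap\Lambda}/Z^-_\Lambda .$$
For any configuration $\omega$, set $e_x(\omega)=0$ if $x\notin D(\omega)$, and otherwise
$$e_x(\omega)=H_x(\omega)+\mathfrak p+\sum_{a=\pm}\sum_{X\ni x}\varphi^a(X)\frac{|X\cap V^a(\omega)|}{|X|\,|X\cap D(\omega)|}.$$
We insert (P1) in the previous formula. The volume terms cancel, and we share each remaining term among the sites of $X\cap D$. This gives
$$\mu^-_\Lambda([\omega])=\exp\Big(-\sum_{x\in D(\omega)}e^\Lambda_x(\omega)\Big),\qquad|e^\Lambda_x-e_x|\le e^{-d(x,\Lambda^c)}.\tag{2.2}$$
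After decreasing $b$ if necessary, $e_x$ and $e_x^\Lambda$ lie in $[b,C]$ on $D(\omega)$. Moreover
$$|e_x(\omega)-e_x(\omega')|\le Ce^{-j}\quad\text{if }\omega=\omega'\text{ on }B_j(x).\tag{2.3}$$

Let $\ell=(\ln N)^2$. The *skeleton* $\omega(\sigma)$ is obtained by erasing the contours of $\sigma$ of diameter at most $\ell$, which we call small. The event $\{\omega(\sigma)=\omega\}$ is contained in $[\omega]$. By (2.1) and (2.2), the expectation of $\exp|D(\omega(\sigma))|$ is at most $\exp(|\Lambda|e^{-\ell})$, so
$$\mu^-_\Lambda\big(|D(\omega(\sigma))|\ge t\big)\le2e^{-t}.\tag{2.4}$$
The set $E_\omega=\{y:\lfloor Ny\rfloor\in V^+(\omega)\}$ has perimeter at most $2d|D(\omega)|/s$.

**Lemma 2.1.** *Let $\sigma,\sigma'$ be independent with law $\mu^-_{NQ}$. Set $a_x=+$ on $V^+(\omega(\sigma))$ and $a_x=-$ elsewhere, and define $a'_x$ in the same way from $\sigma'$. For every local function $f$ of the pair, every box $\mathcal C\subset Q$ and every $\varepsilon>0$, the probability that*
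$$\Big|\sum_{x\in N\mathcal C}\big(f(\theta_x\sigma,\theta_x\sigma')-\mu^{a_x}\otimes\mu^{a'_x}(f)\big)\Big|\ge\varepsilon N^d$$
*is SES.*

*Proof.* We condition on the skeletons. By (2.4), we may suppose that their sets $D$ have at most $N^{d-1/2}$ sites. Tile $N\mathcal C$ with blocks of side $\lceil\ell^2\rceil$. Discard the incomplete blocks and those within distance $\ell$ of these two sets or of $(NQ)^c$. This removes $o(N^d)$ sites.

We examine the other blocks one after the other. At each step, and in both configurations, we reveal the outermost small contours $\gamma$ such that $\widehat\gamma$ is within distance $1$ of the block, together with the spins in $\widehat\gamma$. This determines the sum of $f$ over the sites at depth more than $2\ell$ in the block.

Given the previous steps, each configuration is distributed near such a site $x$ according to some $\mu^a_V$ with $d(x,V^c)\ge\ell-1$, conditioned to have only small contours. By (P2), this condition has probability $1-o(1)$. By (P3), the conditional mean of $f$ is therefore $\mu^{a_x}\otimes\mu^{a'_x}(f)+o(1)$. Azuma's inequality bounds the probability of the deviation by $2\exp(-c\varepsilon^2N^d\ell^{-2d})$. ∎

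A *profile on $Q$* is a measurable function on $Q$ bounded by $\|m\|_\infty$. We use the norm
$$\|u\|_Q=\sup\Big\{\Big|\int_{\mathcal C}u\Big|:\ \mathcal C\subset Q\text{ a box}\Big\}.$$
It metrizes weak convergence, and the space of the profiles is compact. On indicator functions it induces the $L^1$ topology. Changing the spins outside $NQ$ moves $u_\sigma$ by $O(1/N)$ in this norm. Lemma 2.1 with $f=m$ shows that
$$\mu^-_{NQ}\big(\|u_\sigma-1_{E_{\omega(\sigma)}}\|_Q\ge\varepsilon\big)=\mathrm{SES}.\tag{2.5}$$

In $NQ$, both the field and the boundary condition contribute $O(s)$ to the energy. Hence, if $Q\Subset Q'$,
$$\pi^\xi_{NQ}\le e^{Cs}\mu^-_{NQ'}\quad\text{and}\quad\pi^\xi_{NQ,0}\le e^{Cs}\mu^-_{NQ'}\quad\text{on }S^{NQ}.\tag{2.6}$$
Estimates (2.4)–(2.6) give the next lemma.

**Lemma 2.2.** *For every cube $Q$ and every $K$, there is a compact set $\mathcal K$ of indicator functions of sets of finite perimeter such that, for every $\delta>0$ and $N$ large,*
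$$\sup_\xi\pi^\xi_{NQ}\big(\operatorname{dist}(u_\sigma,\mathcal K)\ge\delta\big)\le e^{-Ks}.$$

### 2.3. Exchanging two configurations

The following operation is borrowed from disagreement percolation and cluster swapping [2, 22]. The *clusters* of a pair $(\sigma,\sigma')$ are the components of $\{\sigma\ne\sigma'\}$, two sites being adjacent when their distance is at most $2r$. A site is *$k$-large* if it lies in a cluster of diameter larger than $k$. This is a local property.

Under $\mu^a\otimes\mu^a$, an infinite cluster would produce an infinite chain of external contours of the two configurations, each within distance $2r$ of the previous one. For $\beta$ large, (P2) and the Peierls argument exclude this. So the probability that $0$ is $k$-large tends to $0$ as $k\to\infty$.

For a finite set $X$, let $T_X$ exchange the spins of $\sigma$ and $\sigma'$ at the $k$-large sites of $X$, and on each cluster of diameter at most $k$ whose lexicographically first site is in $X$. Then $T_X$ is an involution. It exchanges all the spins at depth more than $k$ in $X$, and none at distance more than $k$ from $X$. A ball $B_r(x)$ meets at most one cluster. Therefore $T_X$ changes $\sum_x(H_x(\sigma)+H_x(\sigma'))$ by at most
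$$C\,\#\{k\text{-large sites within distance }2r\text{ of both }X\text{ and }X^c\}.\tag{2.7}$$

**Lemma 2.3.** *Let $E,E'\subset Q$ coincide on a finite union of boxes $O\subset Q$, and let $\varepsilon>0$. Let $\mathcal B$ be the set of the pairs with*
$$\|u_\sigma-1_E\|_Q\le\delta,\qquad\|u_{\sigma'}-1_{E'}\|_Q\le\delta$$
*which have more than $\varepsilon N^d$ $k$-large sites in $NO$. Let $\mu$ be $\mu^+$ or $\mu^-_{NQ'}$, where $Q'\Supset Q$. If $k$ is large and $\delta$ is small, then*
$$\int\sup_\xi\pi^\xi_{NQ}\big(\sigma:(\sigma,\sigma')\in\mathcal B\big)\,d\mu(\sigma')=\mathrm{SES}.$$

*Proof.* By (2.6), it suffices to treat two independent samples of $\mu^-_{NQ'}$, with $2\delta$ and $\varepsilon/2$ in place of $\delta$ and $\varepsilon$. By (2.5), up to a SES event, $E_{\omega(\sigma)}$ and $E_{\omega(\sigma')}$ are close to $E$ and $E'$ in $L^1(Q)$. Thus $a_x=a'_x$ outside a small fraction of $NO$. Apply Lemma 2.1 to the indicator of the event that $0$ is $k$-large. ∎

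## 3. The Wulff construction

The usual definition of the surface tension requires a symmetry to cancel the boundary terms. We use the energies $e_x$ instead, since they vanish in both phases. The proof then follows the scheme of [3, 9], with counting arguments in place of correlation inequalities.

### 3.1. The surface tension

Let $\omega^{\mathbf n}$ be equal to $+$ on $\{x\cdot\mathbf n\le0\}$ and to $-$ elsewhere. Let $\mathbb B_\rho$ be the Euclidean ball of radius $\rho$, and let $A_\rho$ be the area of its equatorial disc. A configuration is *anchored* at a finite set $Y$ if each of its contours meets $Y$. We define
$$Z(\rho,\mathbf n)=\max_Y\,2^{-|Y|}\sum_\omega\exp\Big(-\sum_{x\in\mathbb B_\rho}e_x(\omega)\Big),\qquad\tau(\mathbf n)=\liminf_{\rho\to\infty}\frac{-\ln Z(\rho,\mathbf n)}{A_\rho}.$$
The sum runs over the configurations anchored at $Y$ and equal to $\omega^{\mathbf n}$ outside $\mathbb B_{\rho-\sqrt\rho}$.

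**Lemma 3.1.** *The function $\tau$ is finite, positive and Lipschitz.*

*Proof.* Finiteness follows by taking $\omega=\omega^{\mathbf n}$.

Every $\omega$ in the sum satisfies $|D(\omega)\cap\mathbb B_\rho|\ge c\rho^{d-1}$, because $D(\omega)$ separates $V^+$ from $V^-$. Each component of $D(\omega)\cap\mathbb B_\rho$ meets $Y$ or one of the $O(\rho^{d-2})$ sites of $D(\omega^{\mathbf n})$ adjacent to the sphere. These components and their spins determine $\omega$. By (2.1), the sum is at most $2^{|Y|+C\rho^{d-2}}\exp(-c\rho^{d-1})$. Thus $\tau\ge c$.

Now keep $\omega$ in $\mathbb B_\rho$, put $\omega^{\mathbf n'}$ outside, and view the result in $\mathbb B_{\rho+2\sqrt\rho}$. Add to $Y$ the sites of $D$ within distance $2r$ of $\partial\mathbb B_\rho$. By (2.3), both $|Y|$ and the energy increase by at most $(C|\mathbf n-\mathbf n'|+o(1))\rho^{d-1}$. Hence $\tau(\mathbf n')\le\tau(\mathbf n)+C|\mathbf n-\mathbf n'|$. ∎

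For a bounded set $E$ of finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\mathbf n_E$, we set
$$\mathcal P(E)=\int_{\partial^*E}\tau(\mathbf n_E)\,d\mathcal H^{d-1},\qquad F(E)=\mathcal P(E)-|E|.$$

### 3.2. Large deviations at coexistence

**Theorem 3.2.** *Let $E\Subset Q$ have finite perimeter, and let $\varepsilon>0$. For $\delta$ small enough, and then $N$ large enough,*
$$\Big|\frac1s\ln\mu^-_{NQ}\big(\|u_\sigma-1_E\|_Q\le\delta\big)+\mathcal P(E)\Big|\le\varepsilon .$$

*Proof.* By (2.5), we may consider instead the event $|E_{\omega(\sigma)}\triangle E|\le\delta$.

*Lower bound.* By polyhedral approximation and Reshetnyak's continuity theorem, we may suppose that $E$ is a polyhedron. For a face with normal $\mathbf n$, there are arbitrarily large radii $\rho$ such that $Z(\rho,\mathbf n)\ge\exp(-(\tau(\mathbf n)+\varepsilon)A_\rho)$. We select finitely many of them, large and of very different sizes. We pack the dilated face with discs of the largest radius, then the gaps with discs of the next one, and so on. This yields balls with the following properties:

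- their centers are lattice points within distance $d$ of a face of $NE$, and their radii do not depend on $N$;
- they are at distance more than $2r$ from each other and from the other faces;
- they cover all but a fraction $\varepsilon$ of $N\partial E$.

Start from the configuration equal to $+$ on $NE$ and to $-$ elsewhere. In each ball, insert a translate of any configuration counted in $Z(\rho,\mathbf n)$ for the optimal anchor. Let $Y$ consist of the translated anchors, and of the sites of $D$ lying outside the balls or within distance $2r$ of their boundaries. These last sites do not depend on the inserted configurations, and there are at most $C\varepsilon s$ of them. All the resulting configurations $\omega$ are anchored at $Y$. By (2.2) and (2.3),
$$\sum_\omega\mu^-_{NQ}([\omega])\ge2^{|Y|}\exp\big(-(\mathcal P(E)+C\varepsilon)s\big).$$
A given $\sigma$ has at most $|Y|$ contours meeting $Y$, so it belongs to at most $2^{|Y|}$ of the events $[\omega]$. Given $[\omega]$, all the other contours are small with probability $1-o(1)$, by (P2). In that case $|E_{\omega(\sigma)}\triangle E|=o(1)$. This proves the lower bound.

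*Upper bound.* De Giorgi's structure theorem and the Vitali–Besicovitch theorem provide finitely many disjoint small closed balls, with centers $y_i\in\partial^*E$, radii $\rho_i$ and normals $\mathbf n_i$, such that
$$\Big|\sum_i\tau(\mathbf n_i)A_{\rho_i}-\mathcal P(E)\Big|\le\varepsilon,$$
and such that $E$ differs from its tangent half-space in the $i$th ball by a volume at most $\varepsilon^2\rho_i^d$. Take $\delta\le\varepsilon^2\min\rho_i^d$. By (2.4), we need only sum (2.2) over the skeletons with $|E_\omega\triangle E|\le\delta$ and $|D(\omega)|\le(\mathcal P(E)+1)s$.

Let $\omega$ be such a skeleton, and let $x_i=\lfloor Ny_i\rfloor$. By averaging, there is a sphere $\mathbb S_i$ centered at $x_i$, with an integer radius in $[(1-2\varepsilon)\rho_iN,(1-\varepsilon)\rho_iN]$, such that:

- within distance $4r$ of $\mathbb S_i$, the configuration $\omega$ differs from $\omega^{\mathbf n_i}(\cdot-x_i)$ at no more than $C\varepsilon(\rho_iN)^{d-1}$ sites;
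- $\sum_{x\in D(\omega)}e^{-d(x,\mathbb S_i)}=O(N^{d-2})$.

Let $\omega_i$ be equal to $\omega$ inside $\mathbb S_i$ and to $\omega^{\mathbf n_i}(\cdot-x_i)$ outside. By (2.3), the energy of $\omega_i$ in $x_i+\mathbb B_{\rho_iN}$ exceeds that of $\omega$ inside $\mathbb S_i$ by at most $C\varepsilon(\rho_iN)^{d-1}$.

Let $Y$ contain one site of each contour of $\omega$ and, for each $i$, the sites of $D(\omega)\cup D(\omega_i)$ within distance $2r$ of $\mathbb S_i$. There are $O(s/\ell)$ contours. Thus $|Y|\le C\varepsilon s$, and the number of choices for $Y$ and the spheres is at most $\exp(C\varepsilon|\ln\varepsilon|s)$.

Fix such a choice. Then $\omega$ is determined by the configurations $\omega_i$, which are anchored at $Y$, and by the components of $D(\omega)$ outside the spheres, with their spins. These components meet $Y$, so their total weight is at most $2^{|Y|}$ by (2.1). The sum is therefore at most $e^{C\varepsilon s}4^{|Y|}\prod_iZ(\rho_iN,\mathbf n_i)$. The upper bound follows from the definition of $\tau$, since $\varepsilon$ is arbitrary. ∎

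Theorem 3.2 implies that $\mathcal P$ is lower semicontinuous for $L^1$ convergence in a bounded region.

### 3.3. Arbitrary boundary conditions

**Proposition 3.3.** *Let $E,E'\subset Q$ have finite perimeter, with $E\triangle E'\Subset Q$, and let $\varepsilon>0$. For $\delta$ small enough, uniformly in $\xi$,*
$$\pi^\xi_{NQ}\big(\|u_\sigma-1_E\|_Q\le\delta\big)\le e^{(F(E')-F(E)+\varepsilon)s}\,\pi^\xi_{NQ}\big(\|u_\sigma-1_{E'}\|_Q\le4\delta\big)+\mathrm{SES}.$$

*Proof.* Choose concentric cubes $\mathcal C_1\Subset\mathcal C_2\Subset Q\Subset Q'$ with $E\triangle E'\subset\mathcal C_1$. Under $\pi^\xi_{NQ}\otimes\mu^-_{NQ'}$, consider the pairs whose profiles are within $\delta$ of $1_E$ on $Q$ and of $1_{E'}$ on $Q'$. By Lemma 2.3, (2.7) and averaging, up to a SES event, one of the $O(N)$ concentric lattice cubes $X$ between $N\mathcal C_1$ and $N\mathcal C_2$ is such that $T_X$ changes the energy at coexistence by at most $\varepsilon s/4$.

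After the exchange, the profiles are within $4\delta$ of $1_{E'}$ and of $1_E$. The term $N^{-1}\sum m\circ\theta_x$ of the first configuration has increased by at least $(|E'|-|E|-3\delta)s$. Write $\mathcal N(E,\delta)$ for the event that the profile is within $\delta$ of $1_E$. Since $T_X$ is injective,
$$\pi^\xi_{NQ}(\mathcal N(E,\delta))\,\mu^-_{NQ'}(\mathcal N(E',\delta))\le CNe^{(\varepsilon/4+3\delta+|E|-|E'|)s}\,\pi^\xi_{NQ}(\mathcal N(E',4\delta))\,\mu^-_{NQ'}(\mathcal N(E,4\delta))+\mathrm{SES}.$$
Theorem 3.2 completes the proof. ∎

## 4. Isoperimetric results

This section is deterministic. All the sets are bounded and have finite perimeter. Wulff's theorem [11] states that $F(E)\ge\mathcal F(|E|)$, with equality for the dilates of the Wulff crystal. The description of the reduced boundaries of unions and intersections [16, Theorem 16.3] gives
$$F(E\cup G)+F(E\cap G)\le F(E)+F(G).\tag{4.1}$$

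### 4.1. Adding a Wulff droplet

We fix a dilate $W$ of the Wulff crystal such that $\mathcal P(W)\le|W|/2$, and a number $R_0$ such that $W\subset Q_{R_0}$.

**Lemma 4.1.** *For every set $E$, every $\rho\ge0$ and every $y\in\mathbb R^d$,*
$$F(E\cup\rho W)\le F(E)+\Gamma,\qquad F(E\cup(y+W))\le F(E)-\tfrac12|(y+W)\setminus E|.$$

*Proof.* Let $G$ be $\rho W$ or $y+W$, and set $V=|G|$, $V'=|G\cap E|$. By (4.1) and Wulff's theorem, $F(E\cup G)-F(E)\le\mathcal F(V)-\mathcal F(V')$. By concavity, this is at most $(V-V')\mathcal F(V)/V$. The last quantity is at most $\Gamma$, and it is at most $-(V-V')/2$ when $V=|W|$. ∎

### 4.2. The free energy of the traps

The next lemma deals with a set which cannot lower its free energy by a small growth, and which contains no large cube.

**Lemma 4.2.** *There is $c_0\in\,]0,1/d]$, depending only on $\tau$, with the following property. Set*
$$g(V)=\max\big(c_0V,\ \mathcal F(\min(V,V_c))\big).$$
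*Let $R,\delta>0$, and let $E$ be such that:*

(i) *$F(G\cap E)\le F(G)$ for every $G\subset Q_{R+2R_0}$ with $|G\setminus E|\le\delta$;*

(ii) *every cube of side $R_0$ in $Q_{R+2R_0}$ meets $E^c$ in a set of positive volume.*

*Then $F(G)\ge g(|G|)$ for every $G\subset E\cap Q_R$.*

*Proof.* We erode $E$, as in the proof of the Heintze–Karcher inequality, but using only translations. Let $n$ be large. For $(i-1)n\le j<in$, let $z_j$ be $R_0/n$ times the $i$th basis vector. For $0\le j<dn$, set
$$E_0=E,\qquad E_{j+1}=E_j\cap(E_j-z_j),$$
and let $G_j=G\cap E_j$.

For $z\in[0,R_0]^d$, the set $E-z$ satisfies (i) for the subsets of $Q_R$. This property is stable under finite intersections, so each $E_j$ has it. Moreover
$$|G_j\setminus E_{j+1}|\le|G_j\setminus(G_j-z_j)|\le\frac Cn\,\mathcal P(G_j),$$
where $C$ depends only on $\tau$.

Suppose that $F(G_j)\le F(G)$. Then $\mathcal P(G_j)\le F(G)+|G_j|\le\mathcal P(G)$. For $n$ large the volume above is at most $\delta$, and so $F(G_{j+1})\le F(G_j)$. By induction, for every $j$,
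$$F(G_j)\le F(G),\qquad F(G)+|G_{j+1}|\ge\Big(1-\frac Cn\Big)\big(F(G)+|G_j|\big).\tag{4.2}$$

The average of $1_{E^c}(y+z)$ over $z\in(R_0/n)\{0,\dots,n\}^d$ vanishes for $y\in G_{dn}$. As $n\to\infty$, it converges in $L^1(Q_R)$ to $R_0^{-d}|(y+[0,R_0]^d)\setminus E|$. This function is continuous, and positive by (ii). Hence $|G_{dn}|\to0$.

The second part of (4.2) now gives $F(G)\ge e^{-Cd}(F(G)+|G|)$, so $F(G)\ge c_0|G|$. The volumes $|G_j|$ come arbitrarily close to any $V\le|G|$. The first part of (4.2) and Wulff's theorem then give $F(G)\ge\mathcal F(V)$. ∎

### 4.3. Seeds and chains

Let $\eta\in\,]0,1/3[$ and $R\ge R_0$. A *seed* is a set $G\subset Q_R$ such that $|G|\ge V_c$ and $F(G)\le(1-\eta)g(|G|)$. For instance, $W$ is a seed. The *defect* of a profile is
$$\operatorname{def}(u)=\inf\Big\{\int_G(1-u):\ G\text{ a seed}\Big\}.$$
It is a continuous function of $u$, because the seeds have bounded perimeter and so form a relatively compact subset of $L^1$.

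A *$\delta$-chain in $Q$* from $E$ is a sequence $E=E_0\subset\dots\subset E_n$ such that $E_n\setminus E\subset Q$ and $|E_{i+1}\setminus E_i|\le\delta$. Its *height* is $\max_iF(E_i)-F(E)$, and its *gain* is $F(E)-F(E_n)$.

**Proposition 4.3.** *Let $\delta$ be small enough, depending on $\eta$, and let $R'\ge R+2R_0$. Let $E$ be a set and $v=|Q_{R'}\setminus E|$. There is a $\delta$-chain in $Q_{R'+R_0}$ from $E$ with the following properties.*

(a) *If $|W'\setminus E|\le\delta$ for some translate $W'\subset Q_{R'}$ of $W$: height $0$ and gain at least $v/2$.*

(b) *If $\operatorname{def}(1_E)\le\delta/4$: height $0$ and gain at least $(v-(R+2R_0)^d)/2$.*

(c) *In all cases: height at most $\Gamma$ and gain at least $(v-R_0^d)/2-\Gamma$.*

*Proof.* For (a), add $W'$ to $E$. Then move $W'$ by small steps, adding each position, until $Q_{R'}$ is covered. Lemma 4.1 gives the height and the gain. For (c), first add $\rho W$, with $\rho$ increasing by small steps from $0$ to $1$, and then use (a).

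For (b), let $E_{i+1}$ minimize $F$ among the sets obtained by adding to $E_i$ a subset of $Q_{R+2R_0}$ of volume at most $\delta$. A minimizer exists by compactness and lower semicontinuity. We stop after the first step at which the added volume is at most $\delta/2$, and we call $E^*$ the last set. No further addition of volume at most $\delta/2$ lowers $F$. By (4.1), $E^*$ satisfies condition (i) of Lemma 4.2 with $\delta/2$.

Let $G$ be a seed with $|G\setminus E^*|\le\delta/2$. If $E^*$ satisfied (ii), we would have
$$g(|G|-\delta/2)\le F(G\cap E^*)\le F(G)\le(1-\eta)g(|G|).$$
This is impossible for $\delta$ small, since $g$ is uniformly continuous and $g(|G|)\ge\Gamma$. So $E^*$ contains a translate of $W$ lying in $Q_{R+2R_0}$, and we continue with (a). ∎

## 5. Energy barriers and the Dirichlet form

We convert chains into functional inequalities. Let $\sigma^{x,a}$ be $\sigma$ with the spin at $x$ set to $a$. For a Gibbs measure $\pi$ in a finite volume, we write
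$$\mathcal E_x(f)=\frac12\sum_{\sigma,a}\pi(\sigma)c(\theta_x\sigma,a)\big(f(\sigma^{x,a})-f(\sigma)\big)^2,\qquad\mathcal E_\Lambda=\sum_{x\in\Lambda}\mathcal E_x,$$
and $\pi(f^2;A)=\pi(f^21_A)$.

If $\Lambda$ is a box with sides at most $j$, the canonical paths which update the spins in lexicographic order give, as in [20, 17],
$$\operatorname{Var}_{\pi^\xi_\Lambda}(f)\le\exp(C_0j^{d-1})\,\mathcal E_\Lambda(f)\quad\text{for all }\xi.\tag{5.1}$$
We also use an elementary fact, obtained by comparing $f$ with its mean. If $\pi(A)\le p\,\pi(A')+p'$, then
$$\pi(f^2;A)\le4p\,\pi(f^2;A')+(2+4p)\operatorname{Var}_\pi(f)+2p'\pi(f^2).\tag{5.2}$$

**Proposition 5.1.** *For every $\varepsilon>0$ there is $\delta(\varepsilon)>0$ with the following property. Let $Q=Q_\rho$ and $Q'=Q_{\rho+2}$. Let $\mathcal A$ be a closed set of profiles on $Q'$, and let $\Xi,K\ge0$. Suppose that every set $E\subset Q'$ of finite perimeter with $1_E\in\mathcal A$ starts a $\delta(\varepsilon)$-chain in $Q$, of height at most $\Xi$ and gain larger than $K$. Then, for $N$ large, for every $\pi=\pi^\xi_{NQ'}$ and every $f$,*
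$$\pi(f^2;u_\sigma\in\mathcal A)\le e^{(\Xi+\varepsilon)s}\mathcal E_{NQ'}(f)+e^{-Ks}\pi(f^2).$$

*Proof.* Fix $q\le1/4$ such that $C_0(3q)^{d-1}\le\varepsilon/4$.

*Step 1: Refinement of the chains.* Consider a step $E_i\subset E_{i+1}$ of a $\delta$-chain. Choose a grid of mesh $q$ whose walls carry no perimeter of these two sets, and meet $E_{i+1}\setminus E_i$ in an area at most $d\delta/q$. We perform the step one cell at a time, in the increasing order of the variations of $F$ inside the cells. The partial sums of these variations are at most $\max(0,F(E_{i+1})-F(E_i))$, and the walls cost at most $C\delta/q$. So, if $\delta(\varepsilon)$ is small, we obtain a chain with the same gain and with height at most $\Xi+\varepsilon/4$, each step of which takes place in one cell.

*Step 2: One chain.* Let $E_0,\dots,E_n$ be such a chain, with $F_i=F(E_i)$, and let $\varepsilon'>0$. Set
$$\delta_i=7^i\delta_0,\qquad\mathcal N_i=\{\|u_\sigma-1_{E_i}\|_{Q'}\le\delta_i\}.$$
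Let $\mathcal C$ be the cube of side $2q$ concentric with the cell of the $i$th step. We fix the spins outside $N\mathcal C$ in a way compatible with $\mathcal N_i$. Then $\mathcal N_i$ implies $\|u_\sigma-1_{E_i}\|_{\mathcal C}\le\delta_i$, and $\|u_\sigma-1_{E_{i+1}}\|_{\mathcal C}\le4\delta_i$ implies $\mathcal N_{i+1}$.

We apply Proposition 3.3, (5.2) and (5.1) in $N\mathcal C$, and we integrate over the other spins. For $\delta_0$ small, this gives
$$\pi(f^2;\mathcal N_i)\le e^{(F_{i+1}-F_i+\varepsilon')s}\pi(f^2;\mathcal N_{i+1})+e^{((F_{i+1}-F_i)^++\varepsilon/4+\varepsilon')s}\mathcal E_{NQ'}(f)+\mathrm{SES}\cdot\pi(f^2).$$
We iterate, with $n\varepsilon'$ small. For some $K'>K$,
$$\pi(f^2;\mathcal N_0)\le e^{(\Xi+3\varepsilon/4)s}\mathcal E_{NQ'}(f)+e^{-K's}\pi(f^2).\tag{5.3}$$

*Step 3: Compactness.* Tile $Q'$ with cubes $\mathcal C_j$ of side at most $q$. Let $\mathcal K_j$ be given by Lemma 2.2 for $\mathcal C_j$ and $K+1$. The profiles of $\mathcal A$ whose restriction to each $\mathcal C_j$ is in $\mathcal K_j$ form a compact set of indicator functions of sets of finite perimeter. We cover this set by the interiors of finitely many neighborhoods satisfying (5.3).

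By compactness, there is $\delta'>0$ such that every uncovered profile of $\mathcal A$ is at distance at least $\delta'$ from $\mathcal K_j$ on some $\mathcal C_j$. By (5.2) with $p=0$ and (5.1) in $N\mathcal C_j$, such an event contributes at most $2e^{\varepsilon s/4}\mathcal E_{NQ'}(f)+2e^{-(K+1)s}\pi(f^2)$. We conclude by summing these finitely many bounds. ∎

We now fix the constants. Given $\varepsilon,\eta,R$, we choose successively:

- $\delta\le\delta(\varepsilon)$, smaller than $V_c$ and small enough for Proposition 4.3;
- $\zeta\le1/4$ such that $2\zeta(2R_0)^d\le\delta$;
- a large multiple $R'$ of $R$.

Let $\bar u_x$ be the mean of $u_{\theta_x\sigma}$ over $Q_{R'}$, and let $\Lambda_x=x+NQ_{R'+R_0+2}$. We say that a site $x$ is:

- *plus* if $\bar u_x>1-\zeta$;
- *seeded* if $\operatorname{def}(u_{\theta_x\sigma})\le\delta/4$;
- *unstable* if it is not plus, and either it is seeded or $\bar u_x\ge1-2\zeta$.

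**Corollary 5.2.** *Let $\delta'>0$. For $N$ large, for every Gibbs measure $\pi$ in a volume containing $\Lambda_x$ and every $f$,*
$$\pi(f^2;x\text{ not plus})\le e^{(\Gamma+\varepsilon)s}\mathcal E_{\Lambda_x}(f)+e^{-2\Gamma s}\pi(f^2),\tag{5.4}$$
$$\pi(f^2;x\text{ unstable})\le e^{\varepsilon s}\mathcal E_{\Lambda_x}(f)+e^{-2\Gamma s}\pi(f^2),\tag{5.5}$$
$$\pi\big(f^2;x\text{ plus},\ \|u_{\theta_x\sigma}-1\|_{Q_{R'}}\ge\delta'\big)\le e^{\varepsilon s}\mathcal E_{\Lambda_x}(f)+e^{-\delta's/3}\pi(f^2).\tag{5.6}$$

*Proof.* If $E$ has density at least $1-2\zeta$ in $Q_{R'}$, then it fills some subcube of side $R_0$ up to a volume $\delta$, and Proposition 4.3(a) applies. If its density is at most $1-\zeta$, then $v\ge\zeta R'^d$, and all the gains in Proposition 4.3 exceed $2\Gamma$ for $R'$ large. Proposition 5.1 gives (5.4) from (c), (5.5) from (a) and (b), and (5.6) from (a). ∎

## 6. The metastable regime

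We prove that critical cells are rare under $\nu_0$, and we deduce the first part of Theorem 1.2. For later use, we show that they remain rare if, in some region, only the seeds are penalized.

### 6.1. Penalized measures

Set
$$\phi^*(u)=\big(R^d+g(R^d)\big)\min\big(1,(1-4\operatorname{def}(u)/\delta)^+\big).$$
Both $\phi$ and $\phi^*$ are continuous and nondecreasing, and they vanish at $u=0$. For every $G\subset Q_R$,
$$F(G)+\min(\phi,\phi^*)(1_G)\ge(1-\eta)g(|G|).\tag{6.1}$$
Indeed, if $|G|\le V_c$, then $F(G)\ge\mathcal F(|G|)=g(|G|)$, because $\mathcal F(V)\ge V/(d-1)$ on $[0,V_c]$. Suppose that $|G|\ge V_c$. For $\phi^*$, the inequality follows from the definition of a seed. For $\phi$, we have $F(G)+\phi(1_G)\ge\Gamma+|G|-V_c\ge g(|G|)$.

For $\Sigma\subset\mathbb T$, let $\Phi_\Sigma=(NR^d)^{-1}\sum_{x\in\Sigma}\phi(u_{\theta_x\sigma})$, and define $\Phi^*_\Sigma$ in the same way with $\phi^*$. Let $\nu^\Sigma$ be the probability proportional to $\pi\exp(-\Phi^*_\Sigma-\Phi_{\mathbb T\setminus\Sigma})$. Thus $\nu^\varnothing=\nu_0$.

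**Proposition 6.1.** *Let $R$ be large enough, depending on $\eta$. Let $0<V\le V_c$, and let $\mathcal A$ be a closed set of profiles on $Q_R$ such that $1_E\in\mathcal A$ implies $|E|\ge V$. For $N$ large, uniformly in $\mathbb T,\Sigma,x$,*
$$\nu^\Sigma(u_{\theta_x\sigma}\in\mathcal A)\le\exp\big(-(1-3\eta)\mathcal F(V)s\big).$$

*Proof.* Take $x=0$. Let $\eta'$ be small, and let $\rho$ be large in terms of $V,R,\eta'$. Let $E\subset Q_\rho$ have finite perimeter, with $|E\cap Q_R|\ge V$. We show that removing a part of $E$ lowers the penalized free energy by almost $\mathcal F(V)$.

The function $v(t)=|E\cap Q_t|$ lies between $V$ and $t^d$ for $t\ge R$, so it cannot grow exponentially. Hence $v(t'+1)\le(1+\eta')v(t'-2R)$ for some $t'\in[5R,\rho-4R]$. Choose $t\in[t',t'+1]$ such that $\partial Q_t$ carries no perimeter of $E$ and meets $E$ in an area at most $2\eta'v(t)$. Set
$$G=E\cap Q_t,\qquad E'=E\setminus G,\qquad G_y=G\cap(y+Q_R).$$
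Counting the area of the cuts, we get
$$F(E)-F(E')\ge F(G)-C\eta'|G|,\qquad F(G)\ge R^{-d}\int F(G_y)\,dy-\frac CR|G|.$$

Passing from $E$ to $E'$ increases no penalty. For $y\in Q_{t-R}$, the cell $y+Q_R$ is emptied, and we use (6.1). The other cells avoid $Q_{t-2R}$, and for them we use $F(G_y)\ge-|G_y|$. Altogether, $F$ plus the penalty divided by $s$ decreases by at least
$$(1-\eta)I-C\Big(\eta'+\frac1R\Big)|G|-o(1),\qquad I=R^{-d}\int_{Q_{t-R}}g(|G_y|)\,dy .$$

We have $I\ge c_0v(t-2R)\ge c_0|G|/2$. We also have $I\ge\mathcal F(V)$. To see this, write $I$ as an average, over the grids of mesh $R$, of a sum over cells covering $Q_R$, and use the subadditivity of $\mathcal F(\min(\cdot,V_c))$. For $\eta'$ small and $R$ large, the decrease is thus at least $(1-2\eta)\mathcal F(V)-o(1)$.

Now condition on the spins outside $NQ_\rho$. The conditional law has a density between $e^{-Cs}$ and $e^{Cs}$ with respect to $\pi^\xi_{NQ_\rho}$. The logarithm of this density, divided by $s$, is equicontinuous in the profile, up to an error $o(1)$. By Proposition 3.3, some neighborhood of $1_E$ has probability at most $\exp(-(1-5\eta/2)\mathcal F(V)s)$. Lemma 2.2 and a finite covering complete the proof. ∎

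A site $x$ is *critical* if it is seeded or if $\int_{Q_R}u_{\theta_x\sigma}\ge V_c-\delta$. At a site which is not critical both penalties vanish, and $\phi$ still vanishes after one spin flip. Given $\varepsilon$, we take $\eta$ and $\delta$ so small that $(1-3\eta)\mathcal F(V_c-\delta)\ge\Gamma-\varepsilon$. We take $R$ as in Proposition 6.1, with $R^d\ge2V_c$. Then
$$\nu^\Sigma(x\text{ is critical})\le e^{-(\Gamma-\varepsilon)s}.\tag{6.2}$$

### 6.2. Graphical construction

For $\Sigma\subset\mathbb T$, let $\sigma^\Sigma_t$ be the process whose rates are the original ones multiplied by
$$\min\big(1,\exp(\Phi_{\mathbb T\setminus\Sigma}(\sigma)-\Phi_{\mathbb T\setminus\Sigma}(\sigma^{x,a}))\big).$$
It is reversible for $\pi\exp(-\Phi_{\mathbb T\setminus\Sigma})$. We start all these processes from the same sample of $\nu_0$, and we drive them with the same Poisson clocks and uniform marks. Then $\sigma^{\mathbb T}$ is the original process and $\sigma^\varnothing$ is stationary.

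**Lemma 6.2.** *Let $X\subset\mathbb T$ and $t\ge1$. Let $X^+$ be the set of the sites within distance $N^{d+2}t$ of $X$. Outside an event of probability at most*
$$|X^+|N^{d+1}t\,e^{-(\Gamma-\varepsilon)s}+|X|e^{-Nt},$$
*no site of $X^+$ is critical for $\sigma^\varnothing$ before time $t$, and all the processes $\sigma^\Sigma$ coincide on $X$ until time $t$.*

*Proof.* A site which is critical at some time in $[0,t]$ is critical at time $t$, or just before a clock rings in its cell. By stationarity and (6.2), this has probability at most $(1+CN^dt)e^{-(\Gamma-\varepsilon)s}$.

A discrepancy with $\sigma^\varnothing$ can appear only within distance $2RN$ of an earlier discrepancy or of a critical site of $\sigma^\varnothing$. If $X^+$ contains no critical site, a discrepancy in $X$ thus requires a chain of $j=\lfloor N^{d+1}t/(4R)\rfloor$ successive rings, each within distance $2RN$ of the next. The expected number of such chains is at most $|X|(CN^dt)^j/j!\le|X|e^{-Nt}$. ∎

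### 6.3. Proof of the lower bound in Theorem 1.2

Let $\operatorname{Ent}$ denote the relative entropy. We set
$$\Psi(\nu)=\frac{\operatorname{Ent}(\nu|\pi_0)}{|\mathbb T|},\qquad\mathcal D(t)=\mathcal E_0\Big(\sqrt{d\nu_t/d\pi}\Big).$$
The measures $\nu_t$ are translation invariant. The entropy $\operatorname{Ent}(\nu_t|\pi)$ decreases at a rate at least $4|\mathbb T|\mathcal D(t)$, and initially it is at most $\max\Phi_{\mathbb T}\le C|\mathbb T|/N$. Therefore
$$t\mapsto N\Psi(\nu_t)-\nu_t(m)\text{ is nonincreasing},\qquad\Psi(\nu_t)\le\frac CN,\qquad\int_0^\infty\mathcal D(t)\,dt\le1.\tag{6.3}$$

Let $N\to\infty$, with arbitrary tori and times. By (6.3) and the variational principle [14, Chapter 15], every limit point of $\nu_t$ is a translation invariant Gibbs measure at $\lambda_\beta$. By (P3), it is a mixture of $\mu^-$ and $\mu^+$, and the weight of $\mu^+$ is the mean of $m$. So it suffices to prove that $\limsup\nu_t(m)\le0$ in the first part of Theorem 1.2, and that $\liminf\nu_t(m)\ge1$ in the second.

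Let $\kappa<\kappa_d$, and take $\varepsilon<\Gamma-(d+1)\kappa$. Lemma 6.2 with $X=B_r(0)$ gives $\nu_t(m)=\nu_0(m)+o(1)$, uniformly over $t\le e^{\kappa s}$. Now $\nu_0(m)$ is the expectation of $R^{-d}\int_{Q_R}u_\sigma$. Proposition 6.1 with $V$ arbitrarily small shows that $\limsup\nu_0(m)\le0$. ∎

## 7. The relaxation regime

We now prove the second part of Theorem 1.2. Let $\kappa>\kappa_d$. We choose $\alpha\in\,]0,1[$ such that $10d^2\alpha\le\kappa_d$ and $\kappa_d+(d^2+2)\alpha<\kappa$. We take $\varepsilon=\alpha/10$, and the other constants as in Sections 5 and 6. We set
$$L=\lceil e^{(\kappa_d+\alpha)s}\rceil,\quad t_0=e^{(\kappa_d-(d-1)\alpha)s},\quad t_1=e^{(\kappa_d+(d^2+2)\alpha)s},\quad k_*=(t_0e^{-\alpha s})^d .$$

Let $B$ be a cubic box of side $L$, with inner boundary $\partial B$. Let $Y$ be the set of the sites within distance $N^2$ of $\partial B$, and let $\Sigma=B\setminus Y$. The scales are such that, before time $t_0$, nucleation is likely in $B$ but unlikely near $\partial B$.

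Let $n_{\rm seed}$ be the number of seeded sites in $\Sigma$. Let $n_+$ and $n_{\rm un}$ be the numbers of plus sites and of unstable sites in $B$. Clearly $n_{\rm seed}\le n_++n_{\rm un}$. Since $\bar u_x$ changes by $O(1/N)$ between neighbors, a neighbor of a plus site is plus or unstable. The discrete isoperimetric inequalities give
$$\min(n_+,|B|-n_+)\le Cn_{\rm un}^{d/(d-1)},\qquad n_+\le Cn_{\rm un}^{d/(d-1)}\ \text{ if no site of }\partial B\text{ is plus}.\tag{7.1}$$

Our reference measure is $\widehat\pi=\exp(\Phi^*_\Sigma)\,\nu^\Sigma$. It is reversible for $\sigma^\Sigma$, and it is not normalized. Since $\Phi^*_\Sigma\le n_{\rm seed}$, we have
$$\widehat\pi(n_{\rm seed}\le k)\le e^k\quad\text{for all }k\ge0.\tag{7.2}$$
Thus a law with a very small density with respect to $\widehat\pi$ must have many seeded sites.

### 7.1. Nucleation and initial growth

**Proposition 7.1.** *For every event $A$ depending on the spins in $B$,*
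$$\nu_{t_0}(A)\le e^{-k_*}\widehat\pi(A)+e^{-\alpha s/2}.$$

*Proof.* *Step 1: Reduction to a killed process.* Apply Lemma 6.2 to the set $X$ of the sites within distance $2N^2$ of $\partial B$, with $t=t_0$. Since
$$L^{d-1}t_0^2e^{-\Gamma s}\le Ce^{-\alpha s},$$
the exceptional event has probability at most $e^{-3\alpha s/4}$. Outside it, $\sigma^\Sigma$ stays until time $t_0$ in
$$\mathcal M=\{\text{no site of }Y\text{ is critical}\},$$
and it coincides with $\sigma^{\mathbb T}$ on $X$. These two processes have the same rates in $B\setminus X$, so they coincide on $B$.

Let $\mathcal M_0$ be the event that no site of $B\cup Y$ is critical. By (6.2), it has probability at least $1-e^{-\alpha s}$ under both $\nu_0$ and $\nu^\Sigma$. On $\mathcal M_0$ these two measures are proportional, and $\nu^\Sigma=\widehat\pi$. Hence $1_{\mathcal M_0}\nu_0\le2\widehat\pi$.

We run $\sigma^\Sigma$ from $1_{\mathcal M_0}\nu_0$, and we kill it when it leaves $\mathcal M$. Its density $f_t$ with respect to $\widehat\pi$ evolves under a symmetric sub-Markov semigroup. Upper bounds on $f_t$ are therefore preserved, and
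$$\frac d{dt}\widehat\pi(f_t^2)=-2\widehat{\mathcal E}(f_t),$$
where $\widehat{\mathcal E}$ is the Dirichlet form of $\sigma^\Sigma$ under $\widehat\pi$.

*Step 2: Two inequalities.* Let $f$ vanish outside $\mathcal M$, and let $x\in B$. The terms of $\Phi_{\mathbb T\setminus\Sigma}$ which involve spins of $\Lambda_x$ are centered in $Y$. They vanish on $\mathcal M$, and also after one spin flip. Thus (5.4) and (5.5) hold for $\widehat\pi$ and $\widehat{\mathcal E}$, conditionally on the spins outside $\Lambda_x$. Summing over $x\in B$, we get
$$\widehat\pi\big(f^2(|B|-n_+)\big)\le e^{(\Gamma+2\varepsilon)s}\widehat{\mathcal E}(f)+e^{-\Gamma s}\widehat\pi(f^2),$$
$$\widehat\pi(f^2n_{\rm un})\le e^{2\varepsilon s}\widehat{\mathcal E}(f)+e^{-\Gamma s}\widehat\pi(f^2).\tag{7.3}$$
On $\mathcal M$, we have $\bar u_x\le V_c/R^d+o(1)$ for $x\in\partial B$, so no site of $\partial B$ is plus. By (7.1), on $\mathcal M$,
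$$1\le\frac{2(|B|-n_+)}{L^d}+\frac{Cn_{\rm un}}{L^{d-1}},\qquad n_{\rm un}\ge c\,n_{\rm seed}^{(d-1)/d}.\tag{7.4}$$

*Step 3: Nucleation.* We have $e^{\Gamma s}L^{-d}\le t_0e^{-\alpha s}$. The first part of (7.4) and the two inequalities of Step 2 yield
$$\widehat\pi(f^2)\le Ce^{(2\varepsilon-\alpha)s}\,t_0\,\widehat{\mathcal E}(f).$$
So, at time $t_0/2$, we have $\widehat\pi(f^2)\le e^{-2k_0}$ with $k_0=s^2$. We discard the mass on $\{f>e^{-k_0}\}$, which is at most $e^{-k_0}$.

*Step 4: Growth.* We iterate in the manner of Nash [18]. Suppose that $f\le e^{-k}$ at some time, with $k\ge k_0$. By (7.2), from then on $\widehat\pi(f^2;n_{\rm seed}\le k/2)\le e^{-3k/2}$. On the complementary event we use (7.3) and (7.4), and we obtain
$$\widehat\pi(f^2)\le2e^{-3k/2}+Ck^{-(d-1)/d}e^{2\varepsilon s}\,\widehat{\mathcal E}(f).$$
After an additional time $Ce^{2\varepsilon s}k^{1/d}$, we thus have $\widehat\pi(f^2)\le3e^{-3k/2}$. We discard the mass on $\{f>e^{-5k/4}\}$, which is at most $3e^{-k/4}$, and we start again with $5k/4$.

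The level $k_*$ is reached after a total time $Ce^{2\varepsilon s}k_*^{1/d}\le t_0/2$, and the total discarded mass is SES. Together with Step 1, this proves the proposition. ∎

### 7.2. Persistence

We return to the original process. We combine the boundary estimate of Holley and Stroock [15] with a truncated entropy. The truncation gives a statement with high probability, where the entropy itself would only give one in mean.

**Proposition 7.2.** *For every $t\in[t_0,t_1]$, we have $\nu_t(n_{\rm seed}\le k_*/4)\le2e^{-\alpha s/2}$.*

*Proof.* For $\omega\in S^B$, let $\nu_t(\omega)$ and $\widehat\pi(\omega)$ be the marginals, and let $z_t=\nu_t/\widehat\pi$. Let $\chi$ be equal to $0$ below $-3k_*/4$, equal to $1$ above $-k_*/2$, and affine in between. Set
$$\Theta(z)=\int_0^z\chi(\ln y)\,dy,\qquad J(t)=\sum_{\omega\in S^B}\widehat\pi(\omega)\Theta(z_t(\omega)).$$

The set $A=\{z_{t_0}>e^{-3k_*/4}\}$ satisfies $\widehat\pi(A)\le e^{3k_*/4}$. By Proposition 7.1,
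$$J(t_0)\le\nu_{t_0}(A)\le e^{-k_*/4}+e^{-\alpha s/2}.$$
Since $\Theta(z)\ge(z-e^{-k_*/2})^+$, inequality (7.2) gives
$$\nu_t(n_{\rm seed}\le k_*/4)\le J(t)+e^{-k_*/4}.$$

It remains to bound the increase of $J$. We have $J'(t)=\sum_{x\in B}\nu_t(\mathcal L_x\psi)$, where $\psi=\chi(\ln z_t)$ and $\mathcal L_x$ is the generator of the jumps at $x$.

If $x$ is at distance more than $2N^2$ from $\partial B$, then $\mathcal L_x$ acts on $S^B$ and is reversible for the marginal $\widehat\pi$. As $\psi$ is a nondecreasing function of $z_t$, we get $\nu_t(\mathcal L_x\psi)\le0$.

For the other sites $x$, let $j(\omega,\omega')$ be the probability flux under $\nu_t$ between two configurations of $S^B$ which differ only at $x$. Then
$$\nu_t(\mathcal L_x\psi)=\sum_{\omega,\omega'}\big(j(\omega,\omega')-j(\omega',\omega)\big)^+\big(\psi(\omega')-\psi(\omega)\big).$$
The rates and the ratios $\widehat\pi(\omega')/\widehat\pi(\omega)$ are bounded above and below. So $j(\omega,\omega')\ge j(\omega',\omega)$ implies $z_t(\omega')\le Cz_t(\omega)$, and hence $\psi(\omega')-\psi(\omega)\le C/k_*$. By detailed balance and the Cauchy–Schwarz inequality,
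$$\sum_{\omega,\omega'}|j(\omega,\omega')-j(\omega',\omega)|\le\sum_{\sigma,a}\pi(\sigma)c(\theta_x\sigma,a)\Big|\frac{d\nu_t}{d\pi}(\sigma)-\frac{d\nu_t}{d\pi}(\sigma^{x,a})\Big|\le C\sqrt{\mathcal D(t)}.$$
Using (6.3) and the choice of $\alpha$, we conclude that
$$J(t)-J(t_0)\le\frac{CN^2L^{d-1}}{k_*}\int_0^{t_1}\sqrt{\mathcal D}\le\frac{CN^2L^{d-1}\sqrt{t_1}}{k_*}\le e^{-\alpha s}.\qquad∎$$

### 7.3. Invasion

By (6.3), there is a time $t_*\in[t_0,t_1]$ such that $\mathcal D(t_*)\le2/t_1$. We write $\nu=\nu_{t_*}=f^2\pi$. Summing (5.5) over $B$ gives
$$\nu(n_{\rm un})\le e^{2\varepsilon s}L^d/t_1\le Ce^{(2\varepsilon-2\alpha)s}\,k_*^{(d-1)/d}.$$
By Markov's inequality and Proposition 7.2, with probability at least $1-3e^{-\alpha s/2}$,
$$n_{\rm un}\le e^{-\alpha s}k_*^{(d-1)/d}\quad\text{and}\quad n_{\rm seed}>k_*/4 .$$
On this event $n_+\ge k_*/8$, whereas (7.1) gives $\min(n_+,|B|-n_+)\le Ce^{-\alpha s}k_*$. The minimum must therefore be $|B|-n_+$. By translation invariance,
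$$\nu(0\text{ is not plus})\le4e^{-\alpha s/2}.$$
We combine this with (5.6), and we cover an arbitrary cube by translates of $Q_{R'}$. For every cube $Q$ and every $\delta'>0$, there is thus $c>0$ such that
$$\nu\big(\|u_\sigma-1\|_Q>\delta'\big)\le e^{-cs}.\tag{7.5}$$
In particular $\nu_{t_*}(m)\to1$.

### 7.4. Proof of the upper bound in Theorem 1.2

We must pass from the time $t_*$ to all later times. For this we show that the free energy is already almost minimal at time $t_*$.

**Proposition 7.3.** *We have $N\Psi(\nu_{t_*})\to0$.*

*Proof.* Fix a large $\rho$, and let $\Lambda=NQ_\rho$. Set
$$A=\big\{\sigma:\ \nu(\sigma_\Lambda\mid\sigma_{\Lambda^c})\ge e^s\pi^\sigma_{\Lambda,0}(\sigma_\Lambda)\big\}.$$
For every $\xi$ we have $\pi^\xi_{\Lambda,0}(A)\le e^{-s}$. We first prove that $\nu(A)\le e^{-cs}$. To do so we exchange $\sigma$, piece by piece, with an independent sample $\sigma'$ of $\mu^+$. Near $\Lambda$ we identify the torus with $\mathbb Z^d$.

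*Step 1: Good pairs.* Fix $q\le1/4$ with $C_0(3q)^{d-1}\le\varepsilon$. Given a lattice grid of mesh $\lceil qN\rceil$, let $X_1,\dots,X_n$ be its cells meeting $NQ_{\rho+1}$. Their number is bounded. Set
$$(\sigma_i,\sigma'_i)=T_{X_1\cup\dots\cup X_i}(\sigma,\sigma'),\qquad0\le i\le n.$$
A pair is *good* for the grid if each of these maps changes its weight under $\pi\otimes\mu^+$ by a factor at most $e^{\varepsilon s}$.

Let $\varepsilon',\delta'$ be small. Suppose that both profiles are within $\delta'$ of $1$ on $Q_{\rho+3}$, and that $NQ_{\rho+3}$ contains at most $\varepsilon'N^d$ $k$-large sites. Then the pair is good for some grid. Indeed, the field terms contribute at most $3n\delta's$. By (2.7) and averaging over the grids, the other terms contribute at most $C\varepsilon's/q$ for one of them.

Tile $Q_{\rho+3}$ with cubes of side at most $q$. A pair with too many $k$-large sites has too many of them in one of these cubes. For fixed $\sigma'$, we bound the $\nu$-probability of the corresponding event by (5.2) with $p=0$ and (5.1) in that cube. We then integrate over $\sigma'$ with Lemma 2.3. Recall that $\mathcal E_0(f)\le e^{-\alpha s}$. So, for $k$ large and $\delta'$ small, the pairs which have both profiles close to $1$ and too many $k$-large sites have probability at most $e^{-cs}$.

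Finally, $\mu^+(\|u_{\sigma'}-1\|_{Q_{\rho+3}}\le\delta')\ge1/2$ by ergodicity. Together with (7.5), this gives
$$\tfrac12\nu(A)\le e^{-cs}+\sum_{\text{grids}}\int_{\{\sigma\in A,\ \text{good}\}}f(\sigma)^2\,d\pi(\sigma)\,d\mu^+(\sigma').$$

*Step 2: One grid.* Let $f_i$ be $f$ minus its conditional mean under $\pi$ given the spins at distance more than $k$ from $X_i$. Then
$$f(\sigma)=f(\sigma_n)+\sum_{i=1}^n\big(f_i(\sigma_{i-1})-f_i(\sigma_i)\big).$$
We square, use the Cauchy–Schwarz inequality, and change variables in each term. By (5.1), a term containing $f_i$ contributes at most
$$Ce^{\varepsilon s}\pi(f_i^2)\le CN^de^{(2\varepsilon-\alpha)s}.$$

For the first term, we take $(\sigma_n,\sigma'_n)$ as variables. We fix $\sigma_n$, and we fix $\sigma'_n$ outside $\Lambda$. This determines $\sigma$ outside $\Lambda$, because being $k$-large is a local property. Moreover $\sigma=\sigma'_n$ on $NQ_{\rho+1/2}$. Under $\mu^+$, the conditional law of $\sigma_\Lambda$ is therefore $\pi^\sigma_{\Lambda,0}$, and $A$ has conditional probability at most $e^{-s}$. The first term thus contributes at most $Ce^{(\varepsilon-1)s}$.

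There are $O(N^d)$ grids, so $\nu(A)\le e^{-cs}$.

*Step 3: The entropy.* The logarithm of $\nu(\sigma_\Lambda\mid\sigma_{\Lambda^c})/\pi^\sigma_{\Lambda,0}(\sigma_\Lambda)$ is at most $s$ outside $A$, and at most $C|\Lambda|$ on $A$. Its mean is thus at most $2s$. By (P1), the logarithm of the partition function of a box is $\mathfrak p$ times its volume, up to a boundary term. Hence the Shannon entropy of $\sigma_\Lambda$ given $\sigma_{\Lambda^c}$ is at least
$$|\Lambda|\big(\nu(H_0)+\mathfrak p\big)-C\rho^{d-1}s,$$
with $C$ independent of $\rho$.

We pack $\mathbb T$ with disjoint translates of $\Lambda$, leaving out a fraction $o(1/N)$ of the sites. The Shannon entropy of $\nu$ is at least the sum of their conditional entropies. Since the logarithm of the partition function of $\pi_0$ is $(\mathfrak p+o(1/N))|\mathbb T|$, we obtain $N\Psi(\nu)\le C/\rho+o(1)$. It remains to let $\rho\to\infty$. ∎

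Let $t\ge e^{\kappa s}$. Then $t\ge t_1\ge t_*$. By (6.3) and the nonnegativity of $\Psi$,
$$\nu_t(m)\ge\nu_t(m)-N\Psi(\nu_t)\ge\nu_{t_*}(m)-N\Psi(\nu_{t_*}).$$
The right-hand side tends to $1$, uniformly over the tori. By the reduction of Section 6.3, this completes the proof of Theorem 1.2, and hence of Theorem 1.1. ∎

## References

[1] Ambrosio, L., Fusco, N. and Pallara, D. (2000). *Functions of Bounded Variation and Free Discontinuity Problems.* Oxford Univ. Press.

[2] van den Berg, J. (1993). A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. *Comm. Math. Phys.* **152** 161–166.

[3] Bodineau, T. (1999). The Wulff construction in three and more dimensions. *Comm. Math. Phys.* **207** 197–229.

[4] Bodineau, T., Graham, B. and Wouts, M. (2013). Metastability in the dilute Ising model. *Probab. Theory Related Fields* **157** 955–1009. arXiv:1109.0449.

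[5] Bodineau, T. and Presutti, E. (2003). Surface tension and Wulff shape for a lattice model without spin flip symmetry. *Ann. Henri Poincaré* **4** 847–896.

[6] Borgs, C. and Imbrie, J. Z. (1989). A unified approach to phase diagrams in field theory and statistical mechanics. *Comm. Math. Phys.* **123** 305–328.

[7] Capocaccia, D., Cassandro, M. and Olivieri, E. (1974). A study of metastability in the Ising model. *Comm. Math. Phys.* **39** 185–205.

[8] Cerf, R. and Manzo, F. (2013). Nucleation and growth for the Ising model in $d$ dimensions at very low temperatures. *Ann. Probab.* **41** 3697–3785.

[9] Cerf, R. and Pisztora, Á. (2000). On the Wulff crystal in the Ising model. *Ann. Probab.* **28** 947–1017.

[10] Dehghanpour, P. and Schonmann, R. H. (1997). Metropolis dynamics relaxation via nucleation and growth. *Comm. Math. Phys.* **188** 89–119.

[11] Fonseca, I. and Müller, S. (1991). A uniqueness proof for the Wulff theorem. *Proc. Roy. Soc. Edinburgh Sect. A* **119** 125–136.

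[12] Friedli, S. and Velenik, Y. (2017). *Statistical Mechanics of Lattice Systems.* Cambridge Univ. Press.

[13] Gaudillière, A., Milanesi, P. and Vares, M. E. (2020). Asymptotic exponential law for the transition time to equilibrium of the metastable kinetic Ising model with vanishing magnetic field. *J. Stat. Phys.* **179** 263–308. arXiv:1809.07044.

[14] Georgii, H.-O. (2011). *Gibbs Measures and Phase Transitions*, 2nd ed. de Gruyter.

[15] Holley, R. A. and Stroock, D. W. (1977). In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. *Comm. Math. Phys.* **55** 37–45.

[16] Maggi, F. (2012). *Sets of Finite Perimeter and Geometric Variational Problems.* Cambridge Univ. Press.

[17] Martinelli, F. (1999). Lectures on Glauber dynamics for discrete spin models. *Lecture Notes in Math.* **1717** 93–191. Springer.

[18] Nash, J. (1958). Continuity of solutions of parabolic and elliptic equations. *Amer. J. Math.* **80** 931–954.

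[19] Penrose, O. and Lebowitz, J. L. (1971). Rigorous treatment of metastable states in the van der Waals–Maxwell theory. *J. Stat. Phys.* **3** 211–236.

[20] Schonmann, R. H. (1994). Slow droplet-driven relaxation of stochastic Ising models in the vicinity of the phase coexistence region. *Comm. Math. Phys.* **161** 1–49.

[21] Schonmann, R. H. and Shlosman, S. B. (1998). Wulff droplets and the metastable relaxation of kinetic Ising models. *Comm. Math. Phys.* **194** 389–462.

[22] Sheffield, S. (2005). Random surfaces. *Astérisque* **304**.

[23] Shlosman, S. (2017). Crystals in the void. arXiv:1706.08967.

[24] Zahradník, M. (1984). An alternate version of Pirogov–Sinai theory. *Comm. Math. Phys.* **93** 559–581.
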